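\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mat}[1]{\mathbf{#1}}
\newcommand{\sn}[1]{\|#1\|_{\star}}
\newcommand{\tsn}[1]{\|#1\|_{\widetilde\star}}
\DeclareMathOperator{\diag}{diag}

\title{Linear Exchange Markets in $\tO(m\sqrt n)$ Time:\\ Path Following Beyond Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear exchange market is the basic equilibrium model in which incomes depend on prices. Its equilibria can be computed in polynomial time. Unlike those of the linear Fisher market, however, they have no known description as a convex flow, and the high-accuracy algorithms known to us have at least quadratic running-time bounds even on sparse inputs. In this paper, we compute an $\epsilon$-equilibrium of any linear exchange market with $n$ agents and goods and $m$ nonzero parameters in $\tO(m\sqrt n)$ time, where $\tO(\cdot)$ hides polylogarithmic factors in the input parameters and in $1/\epsilon$. The market clears exactly, all budgets are met exactly, and every agent obtains a $1-\epsilon$ fraction of her optimal utility. The classical interior-point bound for this problem is $O(n^4\log(1/\epsilon))$. Our approach adapts a rescaling idea developed for Markov games. The equilibrium conditions are not monotone, but they become so once the spending of each agent is divided by her current budget. The same rescaling turns every Newton system into an Eulerian Laplacian system.
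\end{abstract}

\section{Introduction}
\label{sec:intro}

In an exchange market, agents sell the goods they own and spend the proceeds on goods they prefer. Finding prices at which supply meets demand is one of the oldest computational questions in economics, and the case of linear utilities has long been its main test case. A finite algorithm is due to Eaves~\cite{Eaves76}, and the first polynomial-time algorithms to Jain~\cite{Jain07} and Ye~\cite{Ye08}. Combinatorial algorithms~\cite{DM15,DGM16} and a strongly polynomial one~\cite{GV19} followed.

These algorithms are slow. With $n$ agents and goods, Ye's interior-point method takes $O(n^4\log(1/\epsilon))$ operations to reach accuracy $\epsilon$, and the exact combinatorial algorithms have exponents $7$ and $10$. General tools such as fast matrix multiplication or modern cutting-plane methods can lower the exponent $4$. They manipulate dense $n\times n$ matrices, though, and so take quadratic time even when each agent cares about only a few goods.

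The situation is very different in the \emph{Fisher} market, where budgets are fixed in advance. Its equilibria solve a flow problem with separable convex costs~\cite{Shmyrev09}, and thus benefit from the fast flow algorithms of the last two decades~\cite{DS08,LS14,CKL22}. As Garg and V\'egh~\cite{GV19} point out, no such description is known for exchange markets. The obstacle is a feedback loop: spending determines prices, prices determine incomes, and incomes determine spending. This leaves a basic question open. \emph{Can linear exchange markets be solved to high accuracy at the speed of interior-point methods for flows, and in particular in subquadratic time on sparse inputs?} We answer it affirmatively.

\subsection{Our results}

Our starting point is an idea of Anagnostides, Panageas, Farina and Sandholm~\cite{APFS24}. They study Markov games whose gradient operator violates the Minty property, a weak form of monotonicity. They restore it by multiplying each block of the operator by a positive factor built from the state visitation measure. The factor changes with the iterate, so they put it into the update rule and bound the cost of its drift.

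An exchange market has the same structure. The budget shares of the agents define a Markov chain along which money circulates, and budgets and prices are the visitation measure of that chain. Accordingly, we divide the spending of each agent by her current budget before linearizing. This has two effects. The linearized equilibrium conditions become monotone (Lemma~\ref{lem:mono}), which is what a path-following analysis needs. Moreover, the Newton matrix becomes the Laplacian of an \emph{Eulerian} directed graph, so that a step takes nearly linear time.

It remains to pay for the drift of the budgets. To this end, we tax all incomes and give a unit subsidy to every agent and every good. The subsidy plays the part of the fully supported initial distribution in~\cite{APFS24}. We show that it makes the drift a lower-order term (Lemma~\ref{lem:drift}), even when the complementarity conditions carry the adaptive weights of Lee and Sidford~\cite{LS14,LS19}. Lowering the tax toward zero then leads to our main result.

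\begin{theorem}[Informal; precise version in Theorem~\ref{thm:main}]
An $\epsilon$-equilibrium of a linear exchange market with $n$ agents and goods and $m$ nonzero utilities and endowments can be computed in $\tO(m\sqrt n)$ time, with polylogarithmic dependence on $1/\epsilon$.
\end{theorem}

This is $\tO(n^{3/2})$ on sparse markets and $\tO(n^{5/2})$ on dense ones, and it matches the bound of~\cite{LS14} for minimum-cost flow. It allows arbitrary endowments, needs no connectivity assumption, and does not depend on the spread of the equilibrium prices, which can be exponential in $n$. We stress two limits. The output is a high-accuracy approximation, so we do not improve the bounds for \emph{exact} equilibria. Nor do we reach the almost-linear time now known for flows.

\section{Preliminaries on Exchange Markets}
\label{sec:prels}

\paragraph{Notation} Logarithms are natural. Products, quotients and scalar functions of vectors are taken coordinate-wise. For a positive vector $\tau$ we write $\|x\|_\tau^2=\sum_e\tau_ex_e^2$. The notation $O(\cdot)$ hides absolute constants only. Running time counts arithmetic operations, including evaluations of $\exp$ and $\log$.

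\paragraph{Markets} There is a set $\cA$ of agents and a set $\cG$ of divisible goods, with $n=|\cA|+|\cG|$. Agent $i$ owns $w_{ij}\ge0$ units of good $j$, where $\sum_iw_{ij}=1$, and derives utility $u_{ij}\geq 0$ from each unit of it. Every agent values at least one good. We scale the positive utilities to lie in $[1,U]$, and take $U$ large enough that all positive endowments are at least $1/U$. Let $m\ge n\geq2$ be the number of positive entries of $u$ and $w$ together. From now on, $\tO(\cdot)$ hides powers of $\log(mU/\epsilon)$.

The \emph{edges} of the market are the pairs in $E=\{(i,j):u_{ij}>0\}$, and $d_i\geq 1$ is the degree of agent $i$. Whenever an edge $e$ appears in a formula, $i$ and $j$ denote its agent and its good. At prices $p$, the income of agent $i$ is $M_i=\sum_jw_{ij}p_j$.

\begin{definition}
\label{def:eq}
Prices $p>0$ and an allocation $X\ge0$ form an \emph{$\epsilon$-equilibrium} if $\sum_iX_{ij}=1$ for every good $j$, and every agent $i$ satisfies
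\[
\sum_jp_jX_{ij}=M_i\qquad\text{and}\qquad\sum_ju_{ij}X_{ij}\ge(1-\epsilon)\,M_i\max_j\frac{u_{ij}}{p_j}.
\]
\end{definition}

Only optimality is relaxed here, and it is relaxed multiplicatively for every agent, however poor. The case $\epsilon=0$ is the usual notion of equilibrium.

\paragraph{States} Our algorithm maintains a \emph{state}. It consists of spendings $b\in\R^E_{>0}$, potentials $z\in\R^\cA$, costs $c\in\R^E$, and parameters $\mu>0$ and $\gamma\in[0,1)$. A state determines prices, budgets, slacks and residuals through
\begin{equation}
\label{eq:state}
p_j=1+\sum_ib_{ij},\quad B_i=\sum_jb_{ij},\quad s_e=\log p_j-z_i-c_e,\quad\rho_i=1+\gamma M_i-B_i.
\end{equation}
In words, an outside buyer spends one unit on each good, while each agent receives a unit subsidy and keeps a $\gamma$ fraction of her income. The residual $\rho_i$ is what she leaves unspent. The \emph{true costs} are $c_e=\log u_e$, for which $u_{ij}/p_j=e^{-z_i-s_e}$. The goal is thus to keep $s>0$ and $\rho\approx0$ while driving $bs$ to $0$ and $\gamma$ to $1$. Summing~\eqref{eq:state} gives
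\begin{equation}
\label{eq:money}
(1-\gamma)\sum_jp_j=n-\sum_i\rho_i.
\end{equation}

When $\rho=0$, the vectors $B$ and $p$ count the expected visits of random walks started once from every agent and every good. A walk moves from agent $i$ to good $j$ with probability $b_{ij}/B_i$, moves from good $j$ to agent $i$ with probability $\gamma w_{ij}$, and otherwise stops.

\section{Monotonicity After Rescaling}
\label{sec:mono}

Suppose that the spendings change from $b$ to $b(1+\hat b)$. Let $\hat y$ and $\hat v$ be the resulting relative changes of prices and budgets, and set $\hat x_e=\hat b_e-\hat v_i$. To first order, $\hat x_e$ is the relative change of the budget share $b_e/B_i$. These quantities obey
\begin{equation}
\label{eq:lin}
\sum_jb_e\hat x_e=0,\qquad p_j\hat y_j=\sum_ib_e(\hat v_i+\hat x_e),\qquad B_i\hat v_i=\gamma\sum_jw_{ij}p_j\hat y_j+f_i,
\end{equation}
where $f$ is the amount by which the residual decreases. If the potentials change by $\hat z$, then $s_e$ changes by $\hat y_j-\hat z_i$ to first order.

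The analysis of interior-point methods rests on \emph{monotonicity}: along feasible directions, the changes of two complementary vectors have a nonnegative inner product~\cite{KMY89}. For $b$ and $s$, this inner product is
\[
\sum_eb_e\hat b_e(\hat y_j-\hat z_i)=\sum_jp_j\hat y_j^2-\sum_iB_i\hat v_i\hat z_i.
\]
Let $f=0$. In a Fisher market ($\gamma=0$) we have $\hat v=0$, and monotonicity holds. But $\hat z$ is unconstrained, so the expression is unbounded below as soon as a single budget responds to prices. The remedy is to use $\hat x$ in place of $\hat b$, that is, to work with shares and weight each agent by her current budget.

\begin{lemma}[Rescaled monotonicity]
\label{lem:mono}
If~\eqref{eq:lin} holds, then for every $\hat z\in\R^\cA$,
\[
\sum_eb_e\hat x_e(\hat y_j-\hat z_i)=D(\hat y,\hat v)-\langle f,\hat v\rangle,
\]
where
\begin{align*}
2D(\hat y,\hat v)={}&\sum_eb_e(\hat v_i-\hat y_j)^2+\gamma\sum_{i,j}w_{ij}p_j(\hat v_i-\hat y_j)^2\\
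&+\sum_j\bigl(1+(1-\gamma)p_j\bigr)\hat y_j^2+\sum_i(1-\rho_i)\hat v_i^2.
\end{align*}
\end{lemma}

\paragraph{The rescaled Newton step} Let $s>0$ and $\|\rho\|_\infty\le1/2$. Given a direction $r\in\R^E$ and a vector $f$, we impose~\eqref{eq:lin} together with
\begin{equation}
\label{eq:compl}
\hat x+\hat s=r,\qquad\text{where }\hat s_e=(\hat y_j-\hat z_i)/s_e.
\end{equation}
Eliminating $\hat x$ yields a system in $\xi=(\hat z,\hat y,\hat v)$:
\begin{equation}
\label{eq:newton}
\begin{aligned}
\sum_j\frac{b_e}{s_e}(\hat z_i-\hat y_j)&=-\sum_jb_er_e&&(i\in\cA),\\
\sum_i\frac{b_e}{s_e}(\hat y_j-\hat z_i)+p_j\hat y_j-\sum_ib_e\hat v_i&=\sum_ib_er_e&&(j\in\cG),\\
B_i\hat v_i-\gamma\sum_jw_{ij}p_j\hat y_j&=f_i&&(i\in\cA).
\end{aligned}
\end{equation}
Its matrix $\mat H$ has $O(m)$ nonzero entries, and those off the diagonal are negative. In the three blocks, the row sums are $0$, $1$ and $1-\rho_i$, and the column sums are $0$, $(1-\gamma)p_j$ and $0$. All of these are nonnegative, so $\mat H$ is an Eulerian Laplacian with one vertex deleted. Furthermore,
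\begin{equation}
\label{eq:form}
\xi^\top\mat H\xi=\sum_e\frac{b_e}{s_e}(\hat y_j-\hat z_i)^2+D(\hat y,\hat v)
\end{equation}
is positive definite, so the solution is unique.

The price of the rescaling is that the product $b_es_e$ changes, to first order, by the relative amount $r_e+\hat v_i$ instead of $r_e$. We call $\hat v$ the \emph{drift}. We also view it as a vector on $E$, with entry $\hat v_i$ at $e=(i,j)$.

\paragraph{Weights} Let $L=\lceil\log m\rceil+L_0$ for a sufficiently large absolute constant $L_0$, and set
\[
\theta=1+1/L,\qquad\lambda=L^4,\qquad\eta=L^{-6},\qquad\mu_0=L^{-8},\qquad\delta=L^{-10}/\sqrt n.
\]
For an edge $e$, let $a_e=\one_j-\one_i\in\R^{\cA\cup\cG}$. Given $g\in\R^E_{>0}$, define
\[
\mat N(g)=\sum_eg_ea_ea_e^\top+\sum_{j\in\cG}\one_j\one_j^\top,\qquad R_e(g)=a_e^\top\mat N(g)^{-1}a_e,\qquad\sigma_e(g)=g_eR_e(g).
\]
Thus $R_e(g)$ is an effective resistance in the network with conductances $g$ in which every good is joined to the ground by a unit resistor. The \emph{weights} of a state are the positive solution $\tau$ of
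\begin{equation}
\label{eq:tau}
\tau_e=\frac1{d_i}+\sigma_e(g),\qquad g_e=\tau_e^{-\theta}\,\frac{b_e^2}{\mu}.
\end{equation}
These are regularized Lewis weights as in~\cite{LS19,BLL21}, with the ground resistors added to reflect the subsidies. We measure vectors on $E$ in the norm
\[
\sn{x}=\max\{\|x\|_\infty,\ L^2\|x\|_\tau\}.
\]

\begin{lemma}
\label{lem:weights}
Equation~\eqref{eq:tau} has a unique solution, and the following hold.
\begin{enumerate}
\item[(a)] $1/m\le\tau_e\le2$, $\ 1/2\le\tau_e^{-1/L}\le3$, and $\sum_e\tau_e\le2n$.
\item[(b)] If $\log(b/\sqrt\mu)$ changes by a vector $\phi$ with $\sn\phi\le2\eta$, the new weights $\tau^+$ satisfy
\[
\sn{\log(\tau^+/\tau)}\le\Bigl(1-\frac1{2L+1}+O(L^{-2})\Bigr)\sn\phi.
\]
\item[(c)] A vector $\tilde\tau$ with $\|\log(\tilde\tau/\tau)\|_\infty\le\eta$ can be computed in $O(\log L)$ rounds, each of which approximates all effective resistances of one network within a factor $e^{\pm\eta/4}$.
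\end{enumerate}
\end{lemma}

The edges of one agent can carry total weight $\Omega(n)$, whereas her subsidy is a single unit. It is therefore not obvious that the subsidies control the drift. The next lemma shows that they do. Its proof splits the weight of each edge between the two endpoints, so that every vertex is charged only a constant.

\begin{lemma}[Drift]
\label{lem:drift}
If $\|\rho\|_\infty\le1/2$, then $\|\hat v\|_\tau^2\le8(1+\mu^{-1/2})\,D(\hat y,\hat v)$ for all $\hat y$ and $\hat v$.
\end{lemma}

\begin{definition}
\label{def:valid}
The \emph{centrality} of a state with $s>0$ is $\chi=\log\bigl(bs/(\mu\tau)\bigr)$. The state is \emph{valid} if $\Phi(\chi):=\sum_e\cosh(\lambda\chi_e)\le e^{3L}$ and one of the following holds:
\begin{enumerate}
\item[(V0)] $\gamma=0$, $\ \mu\ge\mu_0$, and $\|\rho\|_1\le L^{-14}/m$;
\item[(V1)] $\gamma>0$, $\ \mu\le\mu_0$, and $\|\rho\|_1\le L^{-10}\sqrt\mu$.
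\end{enumerate}
New parameters $(\mu^+,\gamma^+)$ are \emph{admissible} if $\mu^+$ obeys the same bound relative to $\mu_0$ as in the applicable case, and
\[
|\log(\mu^+/\mu)|\le\delta,\qquad0\le\gamma^+-\gamma\le\delta\sqrt\mu\,\gamma(1-\gamma).
\]
\end{definition}

Every valid state has $\|\chi\|_\infty\le L^{-2}$, $\|\rho\|_1\le1/2$ and $B\ge1/2$.

To take a step, we solve~\eqref{eq:newton} with $f=\rho+(\gamma^+-\gamma)M$, recover $\hat x$ from~\eqref{eq:compl}, and set
\begin{equation}
\label{eq:update}
b_e^+=b_e(1+\hat v_i+\hat x_e),\qquad z_i^+=z_i+\ell(\hat z_i).
\end{equation}
Here $\ell:\R\to\R$ is the $C^1$ function that equals $\log(1+t)$ for $|t|\le2\eta$ and is affine on either side of that interval. The main result of this section is that such a step moves the centrality by $r$, up to an error smaller than the step size.

\begin{theorem}
\label{thm:step}
Consider a valid state, admissible parameters $(\mu^+,\gamma^+)$, and a direction with $\sn r\le e^\eta\eta$. After the update~\eqref{eq:update}, we have $b^+>0$, $s^+>0$, and
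\[
\sn{\chi^+-\chi-r}\le\Bigl(1-\frac1{3L}\Bigr)\eta.
\]
Moreover, $\rho^+=0$ in case (V0), and $\|\rho^+\|_1\le\frac12L^{-10}\sqrt{\mu^+}$ in case (V1).
\end{theorem}

\paragraph{Proof sketch} By Lemma~\ref{lem:mono}, each of $\|\hat x\|_\tau^2$, $\|\hat s\|_\tau^2$ and $D/\mu$ is essentially at most $\|r\|_\tau^2$. The choice of weights converts this into a coordinate-wise bound on $\hat s$. In case (V1), Lemma~\ref{lem:drift} makes the drift smaller than the step by a factor $O(\mu^{1/4})$. In case (V0) there is no feedback at all. The only significant error left is the change of the weights, which is a contraction by Lemma~\ref{lem:weights}. The full proof is in Appendix~\ref{app:mono}.

\section{Path Following in Linear Exchange Markets}
\label{sec:path}

We now turn Theorem~\ref{thm:step} into an algorithm. Since the weights are known only approximately, we choose the direction by steepest descent on $\Phi$, following~\cite{LS14}. Given a valid state and admissible parameters, an \emph{iteration} does the following.
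\begin{enumerate}
\item Compute $\tilde\tau$ as in Lemma~\ref{lem:weights}(c). Define $\tilde\chi$ and $\tsn\cdot$ like $\chi$ and $\sn\cdot$, with $\tilde\tau$ in place of $\tau$.
\item Choose $r$ to minimize $\langle\nabla\Phi(\tilde\chi),r\rangle$ subject to $\tsn r\le\eta$.
\item Solve~\eqref{eq:newton} to high accuracy, and apply~\eqref{eq:update}.
\end{enumerate}

\begin{lemma}
\label{lem:potential}
Suppose that $\Phi(\chi)\le e^{3L}$ and that $r$ is chosen as above. Then $\Phi(\chi^+)\le e^{3L}$ for every $\chi^+$ with $\sn{\chi^+-\chi-r}\le(1-\frac1{4L})\eta$.
\end{lemma}

The gap between $\frac1{3L}$ and $\frac1{4L}$ leaves room for the error of the linear solver.

\paragraph{The schedule} We start from $\gamma=0$, $\mu=1$, $z=0$ and $b_e=1/d_i$. We compute $\tilde\tau$ and choose artificial costs $c_e=\log p_j-\tilde\tau_ed_i$, which make this state valid. We then run four stages. In each iteration, the parameter in question moves toward its target by the largest admissible amount.
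\begin{enumerate}
\item Increase $\mu$ to $\mu_{\max}=L^{10}m^2(m+\log U)$. Then replace $c$ by the true costs.
\item Decrease $\mu$ to $\mu_0$. Then set $\gamma=L^{-14}/(4n)$.
\item Increase $\gamma$ to $1-\epsilon/2$.
\item Decrease $\mu$ to $\min\{\mu_0,\epsilon/(16n)\}$.
\end{enumerate}
The first two stages solve a Fisher market. The third turns on the dependence of incomes on prices, and the fourth sharpens complementarity. Finally, every agent scales her spending down to her true income if necessary, and the unsold goods are bought with the unspent money.

\begin{theorem}
\label{thm:main}
There is a randomized algorithm that, given a linear exchange market and $\epsilon\in(0,1)$, computes an $\epsilon$-equilibrium with probability at least $1-1/m$. It performs $O(\sqrt n\,L^{14}\log(mU/\epsilon))$ iterations, and its total running time is
\[
O\bigl(m\sqrt n\,\log^{O(1)}(mU/\epsilon)\bigr).
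\]
\end{theorem}

The proof is in Appendix~\ref{app:path}. We have made no attempt to optimize the logarithmic factors.

\section{Further Related Work}
\label{sec:related}

Gale~\cite{Gale76} characterized the linear markets that have an exact equilibrium. Convex formulations were found by Nenakov and Primak~\cite{NP83}, Jain~\cite{Jain07}, and Devanur, Garg and V\'egh~\cite{DGV16}. The algorithm closest to ours is Ye's~\cite{Ye08}, which applies an interior-point method to such a formulation, solves dense linear systems, and uses its own measure of accuracy. We work directly with the nonsymmetric complementarity conditions, as Eaves~\cite{Eaves76} did for pivoting, and this is what exposes the Laplacian. For exact equilibria, Duan, Garg and Mehlhorn~\cite{DGM16} obtain $O(n^7\log^3(nU))$ operations, and Garg and V\'egh~\cite{GV19} obtain $O(n^{10}\log^2n)$. Several simpler algorithms have running times polynomial in $1/\epsilon$~\cite{JMS03,GK06,GO12}, and may be preferable at low accuracy.

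Linear markets have the weak gross substitutes property. It is classical that the price-scaled Jacobian of such a market is diagonally dominant at equilibrium~\cite{Negishi58}, and that equilibrium prices satisfy a Minty-type inequality~\cite{ABH59}. The latter underlies ellipsoid algorithms~\cite{CPV05}. Lemma~\ref{lem:mono} is a relative of these facts that holds at every state along the path. The plan of rescaling blocks by visitation measures inside the update, and then bounding the drift of the scaling, comes from~\cite{APFS24}. There it serves a first-order method with a rate polynomial in $1/\epsilon$, and we use none of that paper's theorems.

Laplacian solvers were brought into interior-point methods by Daitch and Spielman~\cite{DS08}. The mixed norm, the potential $\Phi$ and the initialization by switching costs are due to Lee and Sidford~\cite{LS14,LS19}. Lemmas~\ref{lem:weights} and~\ref{lem:potential} adapt arguments from those papers and from~\cite{CP15,BLL21}; we prove them because our weights differ slightly. Gradually lowering a restart probability, as in our third stage, was used in~\cite{CKP16} to compute stationary distributions. The new ingredients are the subsidized path, the rescaled Newton step, and the drift bound.

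\section{Conclusions and Future Work}
\label{sec:conclusion}

We have shown that price-dependent incomes do not put linear markets beyond the reach of Laplacian-based interior-point methods. After a rescaling by budgets, the feedback through incomes adds an Eulerian term to the Newton matrix and a lower-order error to the step.

Two questions remain. The first is whether data structures such as those of~\cite{BLL21,CKL22} can handle the nonsymmetric term, which could give a running time of $\tO(m+n^{3/2})$ or even $m^{1+o(1)}$. The second is whether our path leads to a faster exact algorithm. Exact prices may need $\Omega(n\log U)$ bits, so this would require a much finer dependence on $\log(1/\epsilon)$ than we have established.

\appendix

\section{Additional Preliminaries}
\label{app:prels}

We rely on two published algorithms. An \emph{Eulerian Laplacian} is a square matrix whose off-diagonal entries are nonpositive and whose rows and columns all sum to zero. Both statements below concern a connected graph with $O(m)$ edges, whose weights lie in $[1/W,W]$.

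\begin{theorem}[\cite{CKK18}]
\label{thm:solver}
Let $\mat L$ be an Eulerian Laplacian, let $h\perp\one$, and let $\xi^*$ solve $\mat L\xi^*=h$. For $\kappa\in(0,1)$, one can compute with high probability, in time $O(m\log^{O(1)}(mW/\kappa))$, a vector $\xi$ with
\[
(\xi-\xi^*)^\top\mat L(\xi-\xi^*)\le\kappa^2\,(\xi^*)^\top\mat L\xi^*.
\]
\end{theorem}

\begin{theorem}[\cite{SS11}]
\label{thm:resist}
For $\kappa\in(0,1)$, the effective resistances of all edges of an undirected graph can be approximated within a factor $e^{\pm\kappa}$, with high probability, in time $O(m\kappa^{-2}\log^{O(1)}(mW/\kappa))$.
\end{theorem}

In both cases, $O(\log(1/\zeta))$ repetitions reduce the failure probability to $\zeta$. In the first case we keep the answer with the smallest residual, at a suitably smaller $\kappa$. In the second we take medians.

\section{Omitted Proofs}

\subsection{Proofs from Section~\ref{sec:mono}}
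\label{app:mono}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
The first equation of~\eqref{eq:lin} removes $\hat z$. The second then gives
\[
\sum_eb_e\hat x_e(\hat y_j-\hat z_i)=\sum_jp_j\hat y_j^2-\sum_eb_e\hat v_i\hat y_j.
\]
By the third, $\sum_i\hat v_i\bigl(B_i\hat v_i-\gamma\sum_jw_{ij}p_j\hat y_j-f_i\bigr)=0$. Adding this to the right-hand side, it remains to check that
\[
D(\hat y,\hat v)=\sum_jp_j\hat y_j^2+\sum_iB_i\hat v_i^2-\sum_eb_e\hat v_i\hat y_j-\gamma\sum_{i,j}w_{ij}p_j\hat v_i\hat y_j.
\]
The cross terms agree. In $2D$, the coefficient of $\hat y_j^2$ is $(p_j-1)+\gamma p_j+1+(1-\gamma)p_j=2p_j$, and that of $\hat v_i^2$ is $B_i+\gamma M_i+1-\rho_i=2B_i$. This identity also proves~\eqref{eq:form}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
The matrix $\mat N(g)$ is positive definite because every agent has an edge. Put $h=b^2/\mu$. Equation~\eqref{eq:tau} says that $\tau$ is a fixed point of the map
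\[
\Psi(\tau)_e=\Bigl(\tau_e^\theta/d_i+h_eR_e(\tau^{-\theta}h)\Bigr)^{1/(1+\theta)}.
\]
If $\|\log(\tau/\tau')\|_\infty\le t$, the two matrices $\mat N$ agree within a factor $e^{\theta t}$ in the semidefinite order, and hence so do the resistances. Thus $\Psi$ contracts the distance $\|\log(\tau/\tau')\|_\infty$ by the factor $\theta/(1+\theta)\le2/3$. This proves existence and uniqueness.

Define $\mat P\in\R^{E\times E}$ by $\mat P_{ee'}=\sqrt{g_eg_{e'}}\,a_e^\top\mat N^{-1}a_{e'}$. Then $0\preceq\mat P\preceq\mat I$, the rank of $\mat P$ is at most $n$, and its diagonal is $\sigma$. So $0\le\sigma_e\le1$ and $\sum_e\sigma_e\le n$. Together with $\sum_e1/d_i=|\cA|$ and $m\le e^L$, this gives (a).

For (c), iterate $\Psi$ from the all-ones vector, which is within distance $L$ of $\tau$, using the approximate resistances. Each round maps a distance $t$ to at most $2t/3+\eta/8$. Hence $O(\log L)$ rounds suffice, and all iterates stay within distance $L$ of $\tau$.

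For (b), we first bound the derivative. Let $\mat T=\diag(\tau)$ and $\mat\Lambda=\diag(\sigma)-\mat P^{(2)}$, where $\mat P^{(2)}$ is the entrywise square of $\mat P$. The Jacobian of $\sigma$ with respect to $\log g$ is $\mat\Lambda$. Since $\sum_{e'}\mat P_{ee'}^2\le\sigma_e$, the matrix $\mat\Lambda$ is diagonally dominant. Since $\mat P^{(2)}\succeq0$, we obtain $0\preceq\mat\Lambda\preceq\mat T$. In particular $\mat T+\theta\mat\Lambda$ is invertible, so $\tau$ is smooth in $\log(b/\sqrt\mu)$ by the implicit function theorem.

Let $\psi$ be the derivative of $\log\tau$ in direction $\phi$. The derivative of $\log g$ is $\omega=2\phi-\theta\psi$, and $\mat T\psi=\mat\Lambda\omega$. Therefore
\[
\psi=2(\mat T+\theta\mat\Lambda)^{-1}\mat\Lambda\phi,\qquad\omega=2(\mat T+\theta\mat\Lambda)^{-1}\mat T\phi.
\]
Write $q=2/(1+\theta)=1-1/(2L+1)$. The eigenvalues of $\mat T^{-1/2}\mat\Lambda\mat T^{-1/2}$ lie in $[0,1]$, so $\|\psi\|_\tau\le q\|\phi\|_\tau$ and $\|\omega\|_\tau\le2\|\phi\|_\tau$. Row $e$ of $\mat T\psi=\mat\Lambda\omega$ reads
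\[
(\tau_e+\theta\sigma_e)\psi_e=2\sigma_e\phi_e-\sum_{e'}\mat P_{ee'}^2\omega_{e'}.
\]
As $\mat P_{ee'}^2\le\sigma_e\sigma_{e'}\le\sigma_e\tau_{e'}$, we have $\sum_{e'}\mat P_{ee'}^4/\tau_{e'}\le\sigma_e^2$. By Cauchy--Schwarz, the last sum in the display is at most $\sigma_e\|\omega\|_\tau$ in absolute value. Using $\sigma_e\le\tau_e$, we get $|\psi_e|\le q(\|\phi\|_\infty+\|\phi\|_\tau)$. Altogether,
\[
\sn\psi\le q(1+L^{-2})\sn\phi.
\]

Now integrate along the segment in direction $\phi$. As long as $\log\tau$ has moved by at most $3\eta$ in every coordinate, the current norm and the initial norm agree within a factor $e^{3\eta/2}$. The derivative then has initial norm at most $q(1+L^{-2})e^{3\eta}\sn\phi\le2\eta$. So the threshold $3\eta$ is never reached, and (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Let $\mat\Gamma=\mat N(g)^{-1}$, with $g$ as in~\eqref{eq:tau}. Column $k$ of $\mat\Gamma$ is the electrical potential of a unit current from vertex $k$ to the ground. By the maximum principle, $0\le\mat\Gamma_{k'k}\le\mat\Gamma_{kk}$ for all $k'$. Hence $\sigma_e=\sigma_e^\cA+\sigma_e^\cG$, where
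\[
\sigma_e^\cA=g_e(\mat\Gamma_{ii}-\mat\Gamma_{ij})\ge0,\qquad\sigma_e^\cG=g_e(\mat\Gamma_{jj}-\mat\Gamma_{ij})\ge0.
\]
The diagonal entries of $\mat N\mat\Gamma=\mat I$ give
\[
\sum_{e\ni i}\sigma_e^\cA=1,\qquad\sum_{e\ni j}\sigma_e^\cG+\mat\Gamma_{jj}=1.
\]
In particular $\mat\Gamma_{jj}\le1$, so $\sigma_e^\cG\le g_e$. Since also $\sigma_e^\cG\le\tau_e$,
\[
\sigma_e^\cG\le\sqrt{\tau_eg_e}=\tau_e^{-1/(2L)}\,b_e/\sqrt\mu\le2b_e/\sqrt\mu.
\]
We now write $\tau_e=1/d_i+\sigma_e^\cA+\sigma_e^\cG$, and use $\hat v_i^2\le2\hat y_j^2+2(\hat v_i-\hat y_j)^2$ on the last part. This gives
\[
\|\hat v\|_\tau^2\le2\sum_i\hat v_i^2+2\sum_j\hat y_j^2+\frac4{\sqrt\mu}\sum_eb_e(\hat v_i-\hat y_j)^2.
\]
The claim follows from $D\ge\frac14\sum_i\hat v_i^2+\frac12\sum_j\hat y_j^2+\frac12\sum_eb_e(\hat v_i-\hat y_j)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Write $D=D(\hat y,\hat v)$, $\alpha=1-\gamma$ and $\Delta=\gamma^+-\gamma$. By~\eqref{eq:money}, $\alpha\sum_jp_j\le2n$.

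\emph{Step 1: the forcing term.} In both cases of Definition~\ref{def:valid} we have $\|\rho\|_1\le L^{-10}\sqrt\mu$, and $\|\hat v\|_\infty\le2\sqrt D$. Hence $|\langle\rho,\hat v\rangle|\le2L^{-10}\sqrt{\mu D}$. If $\gamma=0$ then $\Delta=0$. Otherwise, we split
\[
\langle M,\hat v\rangle=\sum_{i,j}w_{ij}p_j(\hat v_i-\hat y_j)+\sum_jp_j\hat y_j
\]
and apply Cauchy--Schwarz to each sum. Since $\Delta\le\delta\sqrt\mu\,\gamma\alpha$,
\[
\Delta|\langle M,\hat v\rangle|\le\Delta\Bigl(\sum_jp_j\Bigr)^{1/2}\Bigl(\sqrt{2D/\gamma}+\sqrt{2D/\alpha}\Bigr)\le2\delta\sqrt\mu\,\sqrt{2n}\,\sqrt{2D}=4L^{-10}\sqrt{\mu D}.
\]
Thus $|\langle f,\hat v\rangle|\le F\sqrt{\mu D}$ with $F=6L^{-10}$.

\emph{Step 2: weighted bounds.} Let $\pi=bs/\mu=\tau e^\chi$. By~\eqref{eq:compl} and Lemma~\ref{lem:mono},
\[
\|r\|_\pi^2=\|\hat x\|_\pi^2+\|\hat s\|_\pi^2+\frac2\mu\bigl(D-\langle f,\hat v\rangle\bigr)\ge\|\hat x\|_\pi^2+\|\hat s\|_\pi^2+\frac D\mu-F^2.
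\]
We have $\|r\|_\tau\le e^\eta L^{-8}$ and $\|\chi\|_\infty\le L^{-2}$. Therefore
\begin{equation}
\label{eq:l2}
\|\hat x\|_\tau,\ \|\hat s\|_\tau\le\bigl(1+O(L^{-2})\bigr)L^{-8},\qquad D=O(\mu L^{-16}).
\end{equation}

\emph{Step 3: coordinate-wise bounds.} From~\eqref{eq:tau},
\[
g_es_e^2=\mu\tau_e\cdot\tau_e^{-1/L}e^{2\chi_e}=\Theta(\mu\tau_e).
\]
Let $\xi_0=(\hat z,\hat y)\in\R^{\cA\cup\cG}$, so that $a_e^\top\xi_0=s_e\hat s_e$. Then
\[
\xi_0^\top\mat N\xi_0=\sum_eg_es_e^2\hat s_e^2+\sum_j\hat y_j^2=O\bigl(\mu\|\hat s\|_\tau^2+D\bigr)=O(\mu L^{-16}).
\]
By Cauchy--Schwarz, $s_e^2\hat s_e^2\le R_e\,\xi_0^\top\mat N\xi_0$, and $R_e\le\tau_e/g_e=O(s_e^2/\mu)$. Hence $\|\hat s\|_\infty=O(L^{-8})=O(\eta L^{-2})$. Since $\hat x=r-\hat s$, combining this with~\eqref{eq:l2} gives
\[
\sn{\hat x},\ \sn{\hat s}\le\bigl(1+O(L^{-2})\bigr)\eta.
\]

\emph{Step 4: the drift.} In case (V1), Lemma~\ref{lem:drift} and~\eqref{eq:l2} yield
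\[
\|\hat v\|_\tau=O(\mu^{1/4}L^{-8})=O(L^{-10}).
\]
In case (V0), the last equation of~\eqref{eq:newton} gives $\hat v_i=\rho_i/B_i$, so $\|\hat v\|_\tau\le2\sqrt{2n}\,L^{-14}/m=O(L^{-10})$. The edges of each agent have total weight at least $1$, so $\|\hat v\|_\infty\le\|\hat v\|_\tau$. In both cases, then, $\sn{\hat v}=O(\eta L^{-2})$. Consequently $\hat b=\hat v+\hat x$ satisfies
\[
\sn{\hat b}\le\bigl(1+O(L^{-2})\bigr)\eta\le2\eta,
\]
and $b^+>0$.

\emph{Step 5: centrality.} By~\eqref{eq:lin}, we have $p^+=p(1+\hat y)$ and $B^+=B(1+\hat v)$ exactly, and $\|\hat y\|_\infty\le\|\hat b\|_\infty\le2\eta$. Thus $\log p_j^+-\log p_j=\ell(\hat y_j)$. Since $\ell'=1+O(\eta)$ on all of $\R$,
\[
s_e^+-s_e=\ell(\hat y_j)-\ell(\hat z_i)=(1+O(\eta))\,s_e\hat s_e.
\]
So $s^+>0$, and in every coordinate $\log(s^+/s)=(1+O(\eta))\hat s$ and $\log(b^+/b)=(1+O(\eta))\hat b$. As $\hat b+\hat s=r+\hat v$,
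\[
\chi^+-\chi-r=\hat v+O(\eta)\bigl(|\hat b|+|\hat s|\bigr)-\log(\mu^+/\mu)\one-\log(\tau^+/\tau).
\]
Because $\delta\sn\one\le\delta L^2\sqrt{2n}=O(\eta L^{-2})$, each of the first three terms has norm $O(\eta L^{-2})$. For the last term, apply Lemma~\ref{lem:weights}(b) to $\phi=\log(b^+/b)-\frac12\log(\mu^+/\mu)\one$, whose norm is at most $(1+O(L^{-2}))\eta$. We conclude that
\[
\sn{\chi^+-\chi-r}\le\Bigl(1-\frac1{2L+1}+O(L^{-2})\Bigr)\eta\le\Bigl(1-\frac1{3L}\Bigr)\eta.
\]

\emph{Step 6: the residual.} By the choice of $f$ and the last equation of~\eqref{eq:newton},
\[
\rho_i^+=1+(\gamma+\Delta)\sum_jw_{ij}p_j(1+\hat y_j)-B_i(1+\hat v_i)=\Delta\sum_jw_{ij}p_j\hat y_j.
\]
This vanishes in case (V0). In case (V1),
\[
\|\rho^+\|_1\le\Delta\Bigl(\sum_jp_j\Bigr)^{1/2}\sqrt{2D/\alpha}\le2L^{-10}\sqrt{\mu D}=O(L^{-18}\mu)\le\tfrac12L^{-10}\sqrt{\mu^+}.\qedhere
\]
\end{proof}

\subsection{Proofs from Section~\ref{sec:path}}
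\label{app:path}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Let $G=\nabla\Phi(\tilde\chi)$, and let $Q=\max\{\langle G,x\rangle:\tsn x\le1\}$, so that $\langle G,r\rangle=-\eta Q$. Put $t=\chi^+-\chi$. The two norms agree within a factor $e^{\eta/2}$. Hence $\tsn{t-r}\le(1-\frac1{5L})\eta$ and $\tsn t\le2\eta$, which gives $\langle G,t\rangle\le-\eta Q/(5L)$.

Every point $\chi'$ between $\chi$ and $\chi^+$ satisfies $\|\chi'-\tilde\chi\|_\infty\le3\eta$. As $\lambda\eta=L^{-2}$,
\[
|\nabla_e\Phi(\chi')-G_e|\le4\lambda^2\eta\cosh(\lambda\tilde\chi_e)\le4L^{-2}(|G_e|+\lambda).
\]
The norm depends only on the absolute values of the coordinates, so $\sum_e|G_e||t_e|\le2\eta Q$. The mean value theorem now yields
\[
\Phi(\chi^+)-\Phi(\chi)\le-\frac{\eta Q}{5L}+8L^{-2}\eta Q+8L^{-4}m\le-\frac{\eta Q}{10L}+m.
\]
If $\Phi(\chi)$ is small the claim is immediate: for $\Phi(\chi)\le e^{3L}/2$ we get $\Phi(\chi^+)\le e^{3L}/2+m\le e^{3L}$. Otherwise, we use $\tsn\one\le2L^2\sqrt n$ and $\|G\|_1\ge\lambda(\Phi(\tilde\chi)-m)\ge\lambda(\Phi(\chi)/2-m)$ to get
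\[
\frac{\eta Q}{10L}\ge\frac{\eta\|G\|_1}{20L^3\sqrt n}\ge\frac{e^{3L}/4-m}{20L^5\sqrt n}\ge m,
\]
since $n\le m\le e^L$. In this case $\Phi$ does not increase.
\end{proof}

Let $K=mU/\epsilon$. We next account for the inexact linear algebra.

\begin{lemma}
\label{lem:iteration}
Consider a valid state with $\mu\in[K^{-O(1)},K^{O(1)}]$, $\gamma\in\{0\}\cup[K^{-O(1)},1-\epsilon/2]$, and $\|c\|_\infty\le3m+\log U$. For any admissible parameters, an iteration can be carried out in $\tO(m)$ time, with any prescribed failure probability $K^{-O(1)}$, so that the new state is valid and
\[
\sn{\chi^+-\chi-r}\le\Bigl(1-\frac1{3L}+L^{-2}\Bigr)\eta.
\]
\end{lemma}

\begin{proof}
We first bound the numbers involved. By~\eqref{eq:money}, $b_e\le p_j\le4n/\epsilon$. By validity, $\mu/(2m)\le b_es_e\le3\mu$. Hence $s_e\ge K^{-O(1)}$. Each agent has an edge with $b_e\ge1/(2m)$, and thus with $s_e\le6m\mu$. Her other slacks differ from this one by at most $\log(4n/\epsilon)+2\|c\|_\infty$. So all of $b_e$, $s_e$ and $p_j$ lie in $[K^{-O(1)},K^{O(1)}]$.

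It follows that the networks in Lemma~\ref{lem:weights}(c) have weights in such a range, and Theorem~\ref{thm:resist} gives $\tilde\tau$ in $\tO(m)$ time. With $G=\nabla\Phi(\tilde\chi)$, an optimal direction is
\[
r_e=-\operatorname{sign}(G_e)\min\{\eta,\ t|G_e|/\tilde\tau_e\},
\]
where $t\in(0,\infty]$ is as large as the constraint $L^2\|r\|_{\tilde\tau}\le\eta$ allows. It is found by sorting the ratios $|G_e|/\tilde\tau_e$, and it satisfies $\sn r\le e^\eta\eta$.

Write~\eqref{eq:newton} as $\mat H\xi=h$, and consider
\[
\mat L=\begin{pmatrix}\mat H&-\mat H\one\\-\one^\top\mat H&\one^\top\mat H\one\end{pmatrix}.
\]
By the row and column sums computed in Section~\ref{sec:mono}, this is an Eulerian Laplacian. Its graph is connected and has $O(m)$ edges, with weights in $[K^{-O(1)},K^{O(1)}]$. A solution of $\mat L\xi'=(h,-\one^\top h)$, shifted so that its last coordinate vanishes, solves $\mat H\xi=h$. By~\eqref{eq:form}, $\xi^\top\mat H\xi\ge K^{-O(1)}\|\xi\|_2^2$ for all $\xi$, and $\|h\|_2\le K^{O(1)}$. For any constant $C$, Theorem~\ref{thm:solver} therefore returns the solution up to an additive error $K^{-C}$ in $\tO(m)$ time.

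We form $b^+$ and $z^+$ from this approximation by~\eqref{eq:compl} and~\eqref{eq:update}, and the remaining quantities by~\eqref{eq:state}. Then $\log b^+$, $\log s^+$ and $\rho^+$ are within $K^{O(1)-C}$ of their values under the exact step. By Lemma~\ref{lem:weights}(b), so is $\log\tau^+$. For $C$ large enough, Theorem~\ref{thm:step} gives the stated bound on $\chi^+$, as well as the residual bound of Definition~\ref{def:valid}. Lemma~\ref{lem:potential} completes the proof of validity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Validity.} Initially $\rho=0$ and $s_e=\tilde\tau_e/b_e$. So $\|\chi\|_\infty\le\eta$ and $\Phi(\chi)\le2m$, and the state is valid. The artificial costs satisfy $\|c\|_\infty\le3m$. Hence Lemma~\ref{lem:iteration} applies throughout the schedule, provided that the two abrupt changes preserve validity.

At the end of the first stage, $b_e\le B_i\le2$, so $s_e\ge\mu_{\max}/(4m)$. Switching the costs changes each slack by at most $3m+\log U$, and affects neither $\tau$ nor $\rho$. It therefore changes $\chi$ by $O(L^{-10}/m)$ in each coordinate, and by $O(L^{-8})=O(\eta L^{-2})$ in the norm $\sn\cdot$. We count this change as part of the last iteration of the stage. The total error of that iteration is still at most $(1-\frac1{4L})\eta$, so Lemma~\ref{lem:potential} applies.

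At the end of the second stage, setting $\gamma=L^{-14}/(4n)$ leaves $\chi$ unchanged and adds $\gamma M$ to $\rho$. Since $\sum_iM_i=\sum_jp_j\le2n$, the new residual satisfies
\[
\|\rho\|_1\le L^{-14}/m+L^{-14}/2\le L^{-14}=L^{-10}\sqrt{\mu_0}.
\]
So (V1) holds.

\emph{Running time.} The stages that change $\mu$ take $O(\delta^{-1}\log K)$ iterations. In the third stage, every full step multiplies $\gamma/(1-\gamma)$ by at least $1+\delta\sqrt{\mu_0}$. That stage therefore takes $O(\sqrt n\,L^{14}\log K)$ iterations. Each iteration costs $\tO(m)$, and a union bound gives the success probability.

\emph{Rounding.} Consider the final state, which has the true costs. For every agent $i$,
\[
\sum_jb_es_e\le2\mu\sum_{e\in E}\tau_e\le4n\mu\le\frac\epsilon4\le\frac\epsilon2B_i.
\]
Let $t_i=\min\{1,M_i/B_i\}$, and give agent $i$ the amount $t_ib_{ij}/p_j$ of each good $j$ that she values. She spends $t_iB_i=\min\{B_i,M_i\}$. This is at most $M_i$. It is also at least $\gamma M_i$, because $B_i=1-\rho_i+\gamma M_i$. Using $u_{ij}/p_j=e^{-z_i-s_e}$, her utility is
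\[
t_ie^{-z_i}\sum_jb_ee^{-s_e}\ge t_ie^{-z_i}\Bigl(B_i-\sum_jb_es_e\Bigr)\ge\Bigl(1-\frac\epsilon2\Bigr)^2M_ie^{-z_i}\ge(1-\epsilon)M_i\max_j\frac{u_{ij}}{p_j},
\]
where the last step uses $s>0$.

No good is oversold, since $\sum_ib_{ij}<p_j$. As $\sum_iM_i=\sum_jp_j$, the total unspent income equals the total value of the unsold goods. We repeatedly let an agent with unspent income buy an unsold good, until her income or the good is exhausted. After at most $n$ such purchases, every good is sold and every income is spent. No utility decreases, so the result is an $\epsilon$-equilibrium.
\end{proof}

\end{document}
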